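\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\def\PP{{\mathbb P}}\def\CC{{\mathbb C}}\def\mm{{\mathfrak m}}
\def\cO{{\mathcal O}}\def\cI{{\mathcal I}}\def\cS{{\mathcal S}}
\def\cL{{\mathcal L}}\def\cZ{{\mathcal Z}}\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}\def\cK{{\mathcal K}}\def\cM{{\mathcal M}}

\begin{document}
\title[Local cohomology and regularity in small codimension]
{Local cohomology and regularity of smooth varieties of small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

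Let $X\subset\PP^r$ be a smooth irreducible complex variety of dimension
$n$, codimension $e\ge2$ and degree $d$. Let $A=S/I_X$ be its homogeneous
coordinate ring and $\mm$ the maximal graded ideal of $A$. For
$1\le i\le n$ we have $H^i_\mm(A)_t=H^i(\PP^r,\cI_X(t))$, and these spaces
vanish for $t<0$ by Kodaira's theorem. The local cohomology of $A$
determines the regularity $\reg X=\reg(A)+1$ and, by a theorem of Herzog,
Popescu and Trung [HPT], the local cohomology of the Rees algebra of $\mm$.
Two long-standing conjectures predict where it vanishes for $t\ge0$.

In high degrees this is the conjecture of Eisenbud and Goto [EG], which for
nondegenerate $X$ reads
$$\reg X\le d-e+1.$$
In low degrees it is the conjecture of Peskine and Van de Ven (see [Sc]):
$$H^i_\mm(A)_t=0\quad\text{for } i\ge1,\ t\ge0,\ i+t<n/(e-1).$$
In this paper we prove a strong form of the second conjecture for a linear
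range of $t$, and we deduce the first one when the codimension is small.

Our main result (Theorem \ref{main}) is that
$$H^i_\mm(A)_t=0\quad\text{for } 1\le i\le n-(t+1)(e-1)$$
if $n\ge 3t(e-1)$. The same holds for all $t\ge0$ if $e=2$, and in any
codimension if the $(t+1)$-secant lines of $X$ fill $\PP^r$. This range of
$i$ contains the conjectured one. For $t=0$ it is the range of Barth's
theorem [Ba], and for $t=i=1$ it is that of Zak's theorem on linear
normality [Z]. In particular the Peskine--Van de Ven conjecture holds in
codimension two, and in every codimension it holds for $t\le n/(3(e-1))$.

The proof also describes the equations of low degree. If $n\ge3t(e-1)$,
the forms of degree at most $t$ in $I_X$ define a complete intersection
which is smooth along $X$. Unless $X$ is itself a complete intersection,
we show that this variety is exactly the union of the $(t+1)$-secant lines
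(Theorem \ref{structure}).

Vanishing in low degrees then gives vanishing in high degrees. We show that
the Eisenbud--Goto conjecture holds for all smooth varieties of codimension
two, and for all smooth varieties of any given codimension $e$ once
$n\ge n_0(e)$ (Corollary \ref{EG}). More precisely, if $X$ is not a complete
intersection, then
\begin{align*}
\reg X&\le d-\tbinom n2 &&\text{for } e=2,\ n\ge4,\\
\reg X&\le d-n^2/5 &&\text{for } n\ge n_0(e)
\end{align*}
(Theorem \ref{regularity}). No restriction is placed on $d$. Hartshorne's
conjecture [H] predicts that $X$ is a complete intersection if $n>2e$. It is
open, and we do not use it.

The Eisenbud--Goto bound was proved for curves in [GLP], for smooth surfaces
in [L1] and for smooth threefolds in $\PP^5$ in [K2]. It fails for singular
varieties [MP]. The published bounds for smooth varieties of arbitrary
dimension have the order of $\min\{e,n\}\cdot d$ [BEL], [KP]. In
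codimension two, $t$-normality was known in smaller ranges; see [R2], [PLS]
and [AO]. We know of no earlier range linear in $t$ in arbitrary
codimension. We do not settle either conjecture in full: the condition
$n\ge3t(e-1)$ loses a factor of three, and our regularity bounds do not
apply when $e$ is comparable to $n$.

Several ideas come from earlier work. The use of multisecant lines and of
the normal vectors they define goes back to Ran [R1], [R2] and to Alzati
and Ottaviani [AO], and Proposition \ref{ranktwo} is a relative form of an
argument of [R1]. Step 1 of Proposition \ref{equation} adapts the general
projection theorem of Gruson and Peskine [GP]. Section 4 builds on the
method of Mather [M] and Beheshti--Eisenbud [BE], and Section 5 on that of
Lazarsfeld [L1] and Kwak [K1]. The new ingredients are the interpolation of
cohomology classes along secant lines followed by a trace, and a similar
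construction of equations.

\section{Secant lines in complete intersections}

We work over $\CC$. An \emph{envelope} of $X$ is a scheme
$W=V(G_1,\dots,G_m)$, where the $G_i\in I_X$ are forms of degrees $d_i\ge2$
whose differentials are independent at every point of $X$. We allow $m=0$,
that is, $W=\PP^r$. If $m>0$ we always assume $n\ge e+2$.

Every subvariety of $\PP^r$ of dimension at least $e$ meets $X$. Hence $W$
is a complete intersection of dimension $w=r-m$ with
$\dim\Sing W\le e-1$. In particular $W$ is normal and irreducible. Put
$$D=d_1+\dots+d_m,\qquad c=w-n-1,$$
so that $m+c=e-1$. If $c\le0$, then $X$ is a complete intersection, because
either $X=W$ or $X$ is a Cartier divisor on $W$ and
$\Pic W=\mathbb Z\,\cO(1)$. We therefore assume $c\ge1$. Let $N$ be the
normal bundle of $X$ in $W$. It has rank $c+1$.

Let $\cS_j$ be the reduced projective scheme of tuples $(L,x_1,\dots,x_j)$,
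where $L\subset W$ is a line and the divisor $x_1+\dots+x_j$ on $L$ is a
subscheme of $X$. We say that $W$ is \emph{$j$-covered} if these lines cover
$W$. In that case every form of degree less than $j$ in $I_X$ belongs to
$I_W$. For $q\in W\setminus X$ let $T_j(q)\subset\cS_j$ be the set of tuples
with $q\in L$, and put
$$\delta_j=r-1-D-jc.$$
If all $d_i\le j$, then
\begin{equation}\label{delta}
\delta_j\ge r-1-j(e-1).
\end{equation}

\begin{Lemma}\label{dimension}
Every component of $T_j(q)$ has dimension at least $\delta_j$, and the map
$x_1:T_j(q)\to X$ is finite.
\end{Lemma}

\begin{proof}
The lines through $q$ with $j$ marked points form a smooth variety of
dimension $r-1+j$. Since $q\in W$, the condition $L\subset W$ is given by
$D$ equations. Near finitely many given points, $X$ is defined in $W$ by
$c+1$ equations. So the condition on the divisor is given locally by
$j(c+1)$ further equations. Finally, $x_1$ determines $L$, and $L\cap X$ is
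finite.
\end{proof}

A normal vector at a point $\hat x\ne0$ of the cone over $X$ is an
$S$-linear map $\nu$ from $I_X/I_W$ to the residue field of $\hat x$. For
$s\in\CC^*$ we obtain a normal vector $s_*\nu$ at $s\hat x$ by
$(s_*\nu)(f)=s^{\deg f}\nu(f)$. The sections of $N(-j)$ are the families
with $\nu_{s\hat x}=s^{-j}s_*\nu_{\hat x}$. The sections of $N^*(j)$ are the
families of functionals with
$\xi_{s\hat x}(s_*\nu)=s^j\xi_{\hat x}(\nu)$.

Let $(L,x_1,\dots,x_j)\in\cS_j$, and let $Q$ be a form on $L$ with divisor
$x_1+\dots+x_j$. We define a normal vector at $\hat x_1$ by
$$\nu_Q(f)=(f|_L/Q)(\hat x_1).$$
It depends regularly on the data and satisfies $\nu_{sQ}=s^{-1}\nu_Q$. It
vanishes if and only if $2x_1+x_2+\dots+x_j$ is a subscheme of $X$. If we
normalize $Q$ by $Q(\hat q)=1$, then $\nu_Q$ is a section of $x_1^*N(-j)$
on $T_j(q)$.

\section{Interpolation of cohomology classes}

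In this section we compare the cohomology of $X$ with that of a covered
envelope. We need the following form of the Kawamata--Viehweg theorem.

\begin{Lemma}\label{KV}
Let $g:V\to\PP^r$ be a morphism from a smooth projective variety, and let
$\Lambda$ be a $g$-nef and $g$-big line bundle. Then
$H^i(V,\Lambda^{-1}\otimes g^*\cO(a))=0$ for all $a$ and all
$i<\dim V-\dim g(V)$.
\end{Lemma}

\begin{proof}
We have $R^jg_*(\omega_V\otimes\Lambda)=0$ for $j>0$. So the Serre dual of
our space is $H^{\dim V-i}(g(V),g_*(\omega_V\otimes\Lambda)(-a))$, which
vanishes for reasons of dimension.
\end{proof}

Fix $t\ge0$ and $\alpha\in H^i(X,\cO_X(t))$. Let $\Sigma$ be a smooth
projective variety with a morphism to $\cS_{t+1}$. It carries a
$\PP^1$-bundle $\rho:\cL\to\Sigma$, a map $u:\cL\to W$, and a relative
divisor $\cZ=x_1+\dots+x_{t+1}$ which $u$ maps into $X$ as a scheme. Write
$H=u^*\cO(1)$. Since $tH-\cZ$ has degree $-1$ on the fibers of $\rho$, the
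restriction map $H^i(\cL,tH)\to H^i(\cZ,tH)$ is bijective. Let
$\hat\alpha\in H^i(\cL,tH)$ be the class which restricts to $u^*\alpha$ on
$\cZ$. Its formation commutes with base change. For $i=0$ this is Lagrange
interpolation. The next lemma says that $\hat\alpha$ also takes the correct
value at any further point of $X$ on the line.

\begin{Lemma}\label{extra}
Assume $i<\delta_{t+2}$. If $\sigma\subset\cL$ is a section of $\rho$ with
$u(\sigma)\subset X$, then $\hat\alpha|_\sigma=(u|_\sigma)^*\alpha$.
\end{Lemma}

\begin{proof}
This is clear if $\sigma$ is one of the $x_j$. Otherwise
$(L,x_1,\dots,x_{t+1},\sigma)$ defines a morphism from $\Sigma$ to a
component of $\cS_{t+2}$. Pull-back along a surjection of smooth projective
varieties is injective on the cohomology of line bundles. So we may first
assume that this morphism factors through a resolution of the component,
and then that $\Sigma$ is this resolution. If all lines of the family lie
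in $X$, then $\hat\alpha=u^*\alpha$ and we are done. Assume that the general
line does not.

The class $u^*\alpha-\hat\alpha$ on the scheme $\cZ+\sigma$ restricts to
zero on $\cZ$. Hence it comes from $H^i(\Sigma,\cM)$, where
$\cM=\cO(tH-\cZ)|_\sigma$. Its restriction to $\sigma$ is obtained by
multiplying with the equation of $\cZ$, that is, by the composite map
$$H^i(\Sigma,\cM)\longrightarrow H^i(\cL,\rho^*\cM(\cZ))
\longrightarrow H^i(\sigma,tH).$$
We show that the middle term is zero.

Let $\Lambda$ be the Pl\"ucker class on $\Sigma$. Let $H_j$ and $H_\sigma$
be the pull-backs of $H$ to $\Sigma$ by $x_j$ and $\sigma$. On $\cL$ the
divisor $x_j$ has class $H+H_j-\Lambda$, and $\sigma$ has class
$H+H_\sigma-\Lambda$. Therefore $\rho^*\cM(\cZ)$ has class
$$tH_\sigma+(t+1)(H-H_\sigma)=(t+2)H-\Lambda-\sigma.$$

The map from $\Sigma$ to the Grassmannian is generically finite. Thus
$\Lambda$ is nef and big on $\sigma$, and it is $u$-nef and $u$-big on
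$\cL$. Near a general point of $\cL$, the fiber of $u$ coincides with
$T_{t+2}(q)$ for some $q\notin X$. Lemma \ref{dimension} gives
$$\dim\cL-\dim u(\cL)\ge\delta_{t+2},\qquad
\dim\sigma-\dim u(\sigma)\ge\delta_{t+2}-1.$$
By Lemma \ref{KV}, both $H^i(\cL,(t+2)H-\Lambda)$ and
$H^{i-1}(\sigma,(t+2)H-\Lambda)$ vanish. Hence
$H^i(\cL,(t+2)H-\Lambda-\sigma)=0$.
\end{proof}

\begin{Theorem}\label{surjective}
Let $W$ be a $(t+1)$-covered envelope of $X$. Then the restriction map
$$H^i(W,\cO_W(t))\longrightarrow H^i(X,\cO_X(t))$$
is surjective for $0\le i<\delta_{t+2}$. Thus $X$ is $t$-normal if
$\delta_{t+2}>0$, and $H^i(X,\cO_X(t))=0$ for $0<i<\delta_{t+2}$.
\end{Theorem}

\begin{proof}
Let $Y$ be the blow-up of $W$ along $X$ and $E$ the exceptional divisor.
Then $E$ is smooth and lies in the smooth locus of $Y$, and the map in
question is $H^i(Y,\cO(t))\to H^i(E,\cO(t))$. Its Serre dual is the
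connecting map
$$\partial:H^{w-1-i}(E,\omega_E(-t))\longrightarrow H^{w-i}(Y,\omega_Y(-t))$$
of the residue sequence. Let $\beta\in\ker\partial$ and
$\alpha\in H^i(X,\cO(t))=H^i(E,\cO(t))$. We have to show that
$\langle\alpha,\beta\rangle=0$.

Let $\Omega\subset\omega_Y$ be the image of the sheaf of K\"ahler
$w$-forms. The quotient is supported on $\Sing W$. Since $D\ge2m$,
$$w-i-1\ge D-m+1+(t+2)c>m+c\ge\dim\Sing W.$$
So $H^{w-i}(\Omega(-t))\to H^{w-i}(\omega_Y(-t))$ is injective. Hence $\beta$
is also killed by the connecting map of
$$0\longrightarrow\Omega\longrightarrow\Omega(E)\longrightarrow\omega_E
\longrightarrow0.$$

The tuples $(L,x_1,\dots,x_{t+1},p)$ with $p\in L$ map onto $W$ by $p$.
Choose an irreducible subvariety of dimension $w$ which still maps onto
$W$, and resolve it. We obtain a smooth projective variety $V$ with a
morphism to $\cS_{t+1}$ and a generically finite surjection $f:V\to Y$
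lifting $p$. We may assume that $f^*E=\sum m_jE_j$ has simple normal
crossing support. Let $f_j:E_j\to E$ be the induced maps. Restricting
$\hat\alpha$ to the section $p$ gives a class
$\tilde\alpha\in H^i(V,f^*\cO(t))$, and Lemma \ref{extra} shows that
$$\tilde\alpha|_{E_j}=f_j^*\alpha\quad\text{for all } j.$$

If $y$ is a local equation of $E$, then $f^*(dy/y\wedge\eta)$ is a section
of $\sum_j\omega_V(E_j)$ with residue $m_jf_j^*\eta$ along $E_j$. So
pull-back of forms maps the above exact sequence to
$$0\longrightarrow\omega_V\longrightarrow\sum_j\omega_V(E_j)
\longrightarrow\bigoplus_j\omega_{E_j}\longrightarrow0.$$
It follows that $\sum_jm_j\partial_j(f_j^*\beta)=0$, where $\partial_j$ is
the connecting map for $E_j\subset V$. Pairing with $\tilde\alpha$ yields
$$0=\sum_jm_j\langle f_j^*\alpha,f_j^*\beta\rangle
=\Big(\sum_jm_j\deg f_j\Big)\langle\alpha,\beta\rangle,$$
where $\deg f_j=0$ if $f_j$ is not dominant. Some $f_j$ is dominant, so
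$\langle\alpha,\beta\rangle=0$. The last assertions hold because $W$ is a
complete intersection.
\end{proof}

\section{Equations of low degree and local cohomology}

To apply Theorem \ref{surjective} we have to find covered envelopes. We
show that if the secant lines of the next order fail to cover $W$, then $X$
has a new equation.

We use Zak's theorem [Z] in the following form. If a smooth irreducible
variety has dimension $n'$ and codimension $e'$ with $n'>2(e'-1)$, then
every section of $\cO(1)$ on it is a linear form, and its $2$-secant lines
fill its linear span.

\begin{Proposition}\label{equation}
Let $k\ge2$ and $n\ge3k(e-1)$. Let $W$ be an envelope with all $d_i\le k$
which is $k$-covered but not $(k+1)$-covered. Then there is a form
$G\in I_X$ of degree $k$ such that $W\cap V(G)$ is an envelope. Moreover,
every point of $W\cap V(G)$ outside $X$ lies on a $k$-secant line contained
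in $W\cap V(G)$.
\end{Proposition}

\begin{proof}
Put $\kappa=k(e-1)$. Then $\kappa\ge2$ and $n\ge3\kappa\ge2\kappa+2$. By
\eqref{delta},
$$\delta_k\ge r-1-\kappa,\qquad\delta_{k+1}\ge n-\kappa.$$
Let $o\in W$ be a general point. Choose coordinates $(y,z)$,
$y\in\CC^r$, with $\hat o=(0,1)$. Let $T$ be the scheme of pairs $(L,Z)$,
where $o\in L\subset W$ and $Z\subset X\cap L$ has length $k$. No line of
$W$ through $o$ is $(k+1)$-secant, so $Z=X\cap L$. Hence $T$ is a nonempty
closed subscheme of the space $\PP^{r-1}$ of lines through $o$. Over a point
$y$ of the cone over $T$, the scheme $Z$ is defined by a polynomial
$$P=z^k+p_1z^{k-1}+\dots+p_k,$$
and $p_1$ is a section of $\cO_T(1)$.

\smallskip
\emph{Step 1: $T$ is smooth of dimension $\delta_k$ at every line $L$ which
misses $\Sing W$.}
Since $Z=X\cap L$, the map $f\mapsto f/P$ generates a direct summand of
$N\otimes\cO_Z$. The quotient $\mathcal Q$ has length $kc$. The natural
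surjection $T_W|_L\to\mathcal Q$ factors through $N_{L/W}$. Let
$N'\subset N_{L/W}$ be the kernel. It has degree $r-1-D-kc=\delta_k$. The
first order deformations of $(L,Z)$ in $(W,X)$ form the space $H^0(N')$.

Stratify the variety of triples $(L,Z,p)$, $p\in L$, by smooth subvarieties.
The general point $o$ is a regular value of $p$ on every stratum. Therefore
$H^0(N')$ generates $N'$ at $o$, and $N'$ has no negative summand. So the
tangent space $H^0(N'(-o))$ of $T$ has dimension $\delta_k$. The claim
follows from Lemma \ref{dimension}.

\smallskip
\emph{Step 2: a section of $N^*(k)$ on a large variety.}
The lines through $o$ which meet $\Sing W$ form a family of dimension at
most $e-1$. So the intersection $T'$ of $T$ with $e$ general hyperplanes is
smooth of dimension $\delta_k-e\ge n-1-\kappa\ge2\kappa-1$. It has
codimension at most $\kappa$ in $\PP^{n-1}$. Hence it is irreducible, and by
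Zak's theorem there is a linear form $l$ with $p_1=l(y)$ on $T'$.

Let $y$ be a point of the cone over $T'$. Let $U$ be the space of vectors
$\dot y\in\CC^r$ which satisfy the $e$ linear equations and the identities
$\partial_{\dot y}G_i(y,z)=0$ in $\CC[z]$. Then $\dim U\ge r-D-e$. The
tangent space of the cone is the kernel of the map
$$J:U\oplus\CC[z]_{<k}\longrightarrow\Hom(I_X/I_W,\cO_Z),\qquad
J(\dot y,\dot P)(f)=\partial_{\dot y}f-\dot P\cdot(f/P).$$
The kernel has dimension $\delta_k-e+1$ and the target has dimension
$k(c+1)$. This forces $\dim U=r-D-e$ and the surjectivity of $J$. The
functional $\dot p_1-l(\dot y)$, where $\dot p_1$ is the coefficient of
$z^{k-1}$ in $\dot P$, vanishes on $\ker J$. So it equals $\eta\circ J$ for
a unique functional $\eta$, which depends regularly on $y$.

Let $F$ be a component of the variety of triples $(L,Z,x)$ with
$(L,Z)\in T'$ and $x\in Z$. Then $\dim F\ge n-1-\kappa$, and $x:F\to X$ is
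finite. For a normal vector $\nu$ at $\hat x=(y,z_0)$ put
$$\xi(\nu)=-\eta\Big(\nu\cdot\frac P{z-z_0}\Big).$$
The argument of $\eta$ is well defined since $z-z_0$ kills $P/(z-z_0)$ in
$\cO_Z$. Under scaling, $\eta$ has weight $1$ and $P/(z-z_0)$ has weight
$k-1$. Thus $\xi$ is a section of $x^*N^*(k)$ on $F$. Since
$J(0,P/(z-z_0))=-\nu_P\cdot P/(z-z_0)$, we have
\begin{equation}\label{one}
\xi(\nu_P)=1.
\end{equation}

\smallskip
\emph{Step 3: construction of $G$.}
Let $\mathcal Y$ be the projective variety of tuples
$(\varphi,L,x_1,\dots,x_k,p)$ with $\varphi\in F$,
$(L,x_1,\dots,x_k)\in\cS_k$, $x_1=x(\varphi)$ and $p\in L$. If $Q$ is a form
on $L$ with divisor $x_1+\dots+x_k$, then
$$\gamma=\xi(\nu_Q)\,Q(\hat p)$$
is independent of the choice of $Q$ and of $\hat x_1$. So $\gamma$ is a
section of $p^*\cO(k)$ on $\mathcal Y$.

The map $p:\mathcal Y\to W$ is surjective. Indeed, for $p\notin X$ the
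subsets $x(F)$ and $x_1(T_k(p))$ of $\PP^r$ meet, because
$(n-1-\kappa)+(r-1-\kappa)\ge r$. If $p=o$, then $L$ is the line belonging
to $\varphi$ and we may take $Q=P$. By \eqref{one}, $\gamma=1$ on the whole
fiber over $o$.

We claim that $\gamma=0$ whenever $p\in X$. This is clear if $L\subset X$ or
if $p$ is one of the $x_j$. Otherwise $(L,x_1,\dots,x_k,p)$ belongs to
$T_{k+1}(q)$ for any $q\in L\setminus X$. If $Q'$ is the corresponding form
of degree $k+1$, then $\nu_Q$ is a multiple of $\nu_{Q'}$. Now
$\xi(\nu_{Q'})$ is a section of $x_1^*\cO(-1)$ on $F\times_XT_{k+1}(q)$.
This variety is finite over $X$, and each of its components has dimension
at least
$$\dim F+\delta_{k+1}-n\ge n-1-2\kappa\ge1.$$
Hence $\xi(\nu_{Q'})=0$, and the claim follows.

Take a component of $\mathcal Y$ which maps onto $W$, and let $W'\to W$ be
the finite part of its Stein factorization. Then $\gamma$ descends to $W'$.
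Since $W$ is normal, the trace of $\gamma$ divided by the degree of $W'$
over $W$ is a section $G$ of $\cO_W(k)$. Its value at a point is an average
of the values of $\gamma$ over that point. Thus $G$ is a form of degree $k$
with $G|_X=0$ and $G(\hat o)=1$.

\smallskip
\emph{Step 4: $W\cap V(G)$ is an envelope.}
On $T_k(o)$ we have $G|_L=P$, hence $\nu_P(G)=1$. So the section $dG$ of
$N^*(k)$ has no zero on $x_1(T_k(o))$, a closed set of dimension at least
$r-1-\kappa$. If the zero locus of $dG$ on $X$ were nonempty, it would have
dimension at least $n-e\ge\kappa+1$ and would meet this set. Hence $dG$
vanishes nowhere on $X$.

Finally, let $q\in W\cap V(G)$, $q\notin X$. On any line of $T_k(q)$ the
form $G$ vanishes on a divisor of degree $k+1$. So this line lies in
$V(G)$.
\end{proof}

\begin{Theorem}\label{structure}
Let $X$ be nondegenerate and not a complete intersection. Let $t\ge1$ and
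$n\ge3t(e-1)$. Then $X$ has a $(t+1)$-covered envelope $W$ with all
$d_i\le t$. The ideal $I_W$ is generated by the forms of degree at most $t$
in $I_X$, and $W$ is the union of the $(t+1)$-secant lines of $X$.
\end{Theorem}

\begin{proof}
By Zak's theorem $\PP^r$ is $2$-covered. Let $2\le k\le t$, and let $W$ be a
$k$-covered envelope with all $d_i\le k$. If $W$ is not $(k+1)$-covered,
Proposition \ref{equation} yields a smaller envelope with the same
properties. The number $c$ drops by one, but it stays positive since $X$ is
not a complete intersection. After finitely many steps we reach a
$(k+1)$-covered envelope, and the first assertion follows by induction on
$k$. The others hold because a form of degree at most $t$ in $I_X$ vanishes
on every $(t+1)$-secant line.
\end{proof}

If $X$ has codimension two in $W$, the range can be enlarged.

\begin{Proposition}\label{ranktwo}
Let $W$ be a smooth envelope with $c=1$, and let $n\ge e+2$. Assume that $W$
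is $k$-covered but not $(k+1)$-covered, and that $\delta_k\ge2$. Then $X$ is
a complete intersection.
\end{Proposition}

\begin{proof}
By the Barth--Larsen theorem (see [H]), $\det N=\cO_X(a)$ for some $a$.
Serre's construction gives a bundle $\cE$ of rank two on $W$ with
$\cE|_X=N$ and an exact sequence
$$0\longrightarrow\cO_W\longrightarrow\cE\longrightarrow\cI_{X/W}(a)
\longrightarrow0.$$
By the Lefschetz theorem, $c_2(\cE)$ is a multiple of $H^2$. For general
$o\in W$, the section $\nu_Q$ of $x_1^*N(-k)$ has no zero on $T_k(o)$, which
has dimension at least $2$. Hence $c_2(\cE(-k))=0$, and so
$$c_2(\cE(-j))=(j-k)(j-a+k)H^2\quad\text{for all } j.$$

The bundle $\cE$ is not slope stable. If $a\ne2k$, this follows from
Bogomolov's inequality, since $c_1^2-4c_2=(a-2k)^2H^2$. If $a=2k$ and $\cE$
were stable, then $\cE(-k)$ would be flat by [UY]. It would then be trivial,
as $W$ is simply connected, and this contradicts stability.

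Let $j$ be maximal with $H^0(\cE(-j))\ne0$. Then $2j\ge a$. A nonzero
section of $\cE(-j)$ vanishes in codimension two or nowhere, so
$(j-k)(j-a+k)\ge0$. It follows that $j\ge\max\{k,a-k\}$. The section gives a
nonzero element of $H^0(\cI_{X/W}(a-j))$. Since $W$ is $k$-covered,
$a-j\ge k$. Hence $j=a-k$ and $c_2(\cE(-j))=0$. So the section vanishes
nowhere, $\cE$ splits, and $X$ is a complete intersection.
\end{proof}

\begin{Theorem}\label{main}
Let $t\ge0$, and assume that one of the following conditions holds:
\par\noindent{\rm(i)} the $(t+1)$-secant lines of $X$ fill $\PP^r$,
\par\noindent{\rm(ii)} $n\ge3t(e-1)$,
\par\noindent{\rm(iii)} $e=2$.
\par\noindent Then $H^i_\mm(A)_t=0$ for $1\le i\le n-(t+1)(e-1)$.
\end{Theorem}

\begin{proof}
For $W=\PP^r$ we have $\delta_{t+2}=n-(t+1)(e-1)$. So Theorem
\ref{surjective} settles case (i), and in particular the case $t=0$. Let
$t\ge1$. We may assume that $X$ is not a complete intersection and, after
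passing to its linear span, that it is nondegenerate. In case (ii) we apply
Theorem \ref{surjective} to the envelope of Theorem \ref{structure} and use
\eqref{delta}.

In case (iii) there is nothing to prove unless $t\le n-2$. If $n=3$, then
$t=1$ and (ii) applies. Let $n\ge4$. For $W=\PP^r$ we have
$\delta_k=n+1-k$. By Proposition \ref{ranktwo} and induction on $k$, the
space $\PP^r$ is $n$-covered. Hence (i) applies.
\end{proof}

If $(i+t)(e-1)<n$ and $i\ge1$, then $i\le n-(t+1)(e-1)$. This gives the
following.

\begin{Corollary}
The Peskine--Van de Ven conjecture holds for $e=2$. For arbitrary $e$ it
holds in all degrees $t\le n/(3(e-1))$.
\end{Corollary}

\noindent{\bf Example.} The bound on $i$ in Theorem \ref{main} is sharp for
$t=0,1,2$. We have $H^2_\mm(A)_0\ne0$ for the elliptic quintic scroll in
$\PP^4$, $H^1_\mm(A)_1\ne0$ for the Veronese surface in $\PP^4$, and
$H^1_\mm(A)_2\ne0$ for the Palatini threefold in $\PP^5$.

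\section{Fibers of a general projection}

This section is auxiliary. Let $\pi:X\to\PP^{n+1}$ be given by very general
linear forms $\ell_0,\dots,\ell_{n+1}$. We need bounds for the fibers of
$\pi$, including the regularity bound proposed for this projection in
[BE, Conjecture 1.3]. A bar over an ideal denotes its integral closure.

\begin{Lemma}\label{closure}
If $I\subset\cO_X$ is the ideal of a fiber of $\pi$, then $\bar I$ has
colength at most $n+1$.
\end{Lemma}

\begin{proof}
If a local section $g$ does not belong to $\bar I$, then some arc on $X$
satisfies $\operatorname{ord}g<\operatorname{ord}I$. So a truncation
$\Spec\CC[s]/(s^a)\to X$ of this arc kills $I$ but not $g$. It therefore
suffices to show the following. If $\Theta$ is a finite disjoint union of
schemes $\Spec\CC[s]/(s^a)$ and $\gamma:\Theta\to X$ factors through a fiber
of $\pi$, then the image of $\gamma$ has length at most $n+1$. There are
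countably many $\Theta$, so we may fix one. By symmetry we may assume that
$\gamma^*\ell_0$ is invertible.

Consider the variety of triples $(\ell,b,\gamma)$, where
$b\in\CC^{n+1}$, $\gamma^*(\ell_j/\ell_0)=b_j$ for $j=1,\dots,n+1$, and the
image of $\gamma$ has length at least $n+2$. Suppose that it dominates the
space of all $\ell$. By generic smoothness, there is a triple at which every
tangent vector $\dot\ell$ lifts to a tangent vector
$(\dot\ell,\dot b,\dot\gamma)$.

Let $M$ be the cokernel of $d\pi:\gamma^*T_X\to\cO_\Theta^{n+1}$, and let
$U\subset M$ be the image of $\CC^{n+1}$. For $\dot\ell_0=0$ the linearized
equations say that $(\gamma^*(\dot\ell_j/\ell_0))_j=\dot b$ in $M$. Since
the $\dot\ell_j$ are arbitrary linear forms, $U$ is a module over the
coordinate ring $C\subset\cO_\Theta$ of the image of $\gamma$. On each
component of $\Theta$, the Smith normal form shows that the image of $d\pi$
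lies in a free direct summand of rank $n$. So a general vector of
$\CC^{n+1}$ generates a free $\cO_\Theta$-submodule of $M$. Hence
$\dim C\le\dim U\le n+1$, a contradiction.
\end{proof}

\begin{Lemma}\label{loewy}
Let $(\cO,\mathfrak n)$ be the local ring of $X$ at a point and $I$ an
$\mathfrak n$-primary ideal. If $\bar I$ has colength $\lambda$, then
$\mathfrak n^\lambda\subset I$.
\end{Lemma}

\begin{proof}
By Skoda's theorem [L2, 9.6.21], the multiplier ideal $\mathcal J(I^n)$ is
contained in $I$. Let $v$ be the valuation of a divisor over the point on a
log resolution of $I$, and let $k_v$ be its discrepancy. It suffices to show
that $\lambda v(\mathfrak n)+k_v\ge nv(I)$.

Choose regular parameters $x_1,\dots,x_n$ with $v(x_1)=v(\mathfrak n)$. Let
$M_i$ be the $\CC[x_1]$-submodule of $\cO/\bar I$ generated by
$1,x_2,\dots,x_i$. Put $M_0=0$, and let $a_i$ be the length of
$M_i/M_{i-1}$. Then $a:=\sum a_i\le\lambda$, and $\bar I$ contains
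$g_1=x_1^{a_1}$ and polynomials
$$g_i=x_1^{a_i}x_i+h_i(x_1,\dots,x_{i-1}),\qquad i=2,\dots,n.$$
Their Jacobian determinant is $a_1x_1^{a-1}$. On the resolution, the form
$dg_1\wedge\dots\wedge dg_n$ has order at least $\sum v(g_i)-1$ along the
divisor. Hence $(a-1)v(\mathfrak n)+k_v\ge nv(I)-1$, which implies the
assertion.
\end{proof}

\begin{Proposition}\label{fibers}
Let $Z$ be a fiber of $\pi$. Then the forms of degree $n$ map onto
$H^0(\cO_Z(n))$, and $Z$ has length at most $(e-1)!\,(n+1)$.
\end{Proposition}

\begin{proof}
Let $\lambda_x$ be the colength at $x\in Z$ of the integral closure of the
ideal $I$ of $Z$. By the two lemmas, $\sum\lambda_x\le n+1$ and $Z$ is
contained in the scheme of fat points $\sum\lambda_xx$ of $\PP^r$. This
scheme imposes independent conditions on forms of degree
$\sum\lambda_x-1$.

As $Z$ lies in an affine space of dimension $e-1$, it lies near $x$ on a
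smooth subvariety of $X$ of dimension at most $e-1$. On this subvariety, the
colength of $I$ is at most its multiplicity. By Lech's inequality [Le],
applied to the integral closure, the multiplicity is at most
$(e-1)!\,\lambda_x$.
\end{proof}

\section{Regularity of varieties of small codimension}

Let $X$ be nondegenerate and $\pi$ as in Section 4. Write
$S=B[z_1,\dots,z_{e-1}]$, where $B=\CC[\ell_0,\dots,\ell_{n+1}]$. For an
envelope $W$, the ring $S/I_W$ is a free $B$-module, and
$$\bar A=S/(I_W,\ell_0,\dots,\ell_{n+1})$$
is a complete intersection quotient of $\CC[z]$ of dimension $c$. A fiber
$Z$ of $\pi$ lies in an affine space with coordinates $z$, so $\cO_Z$ is
filtered by degree. The associated graded ring $\gr\cO_Z$ is a quotient of
$\bar A$, and $\gr_j\cO_Z=0$ for $j>n$ by Proposition \ref{fibers}.

\begin{Lemma}\label{bound}
Let $W$ be a $b$-covered envelope, where $2\le b\le n$ and $\delta_b\ge1$.
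Let $V_j\subset\CC[z]_j$, $0\le j\le n$, be subspaces such that $V_j$ maps
isomorphically onto $\bar A_j$ for $j<b$, and onto $\gr_j\cO_Z$ for all $j$
and all fibers $Z$. Then
$$\reg X\le d+b+\sum_{j=0}^n(j-b)\dim V_j.$$
\end{Lemma}

\begin{proof}
Put $\cF=\bigoplus_jV_j\otimes\cO(-j)$ on $\PP^{n+1}$. By Nakayama's lemma
we have an exact sequence
$$0\longrightarrow\cK\longrightarrow\cF\longrightarrow\pi_*\cO_X
\longrightarrow0.$$
Since $\pi_*\cO_X$ is Cohen--Macaulay of codimension one, $\cK$ is locally
free. Its rank is $v=\sum\dim V_j$, and
$\det\cK=\cO(-d-\sum j\dim V_j)$.

We claim that $\cK^*$ is $(-b)$-regular. By Serre duality this means that
$H^j(\cK(b-1-j))=0$ for $0\le j\le n$. Note that $H^0(\cF(t))=(S/I_W)_t$ for
$t<b$. For $j=0$ the claim holds because $W$ is $b$-covered. For $j=1$ it
says that $X$ is $(b-2)$-normal, which follows from Theorem
\ref{surjective}. For $j\ge2$ the space in question is $H^{j-1}(\cO_X(t))$
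with $t=b-1-j$. If $t<0$, it vanishes by Kodaira's theorem. If $t\ge0$, it
vanishes by Theorem \ref{surjective}, since
$\delta_{t+2}=\delta_b+(j-1)c>j-1$.

By [L2, 1.8.10], $\bigwedge^{v-1}\cK^*$ is $(-b(v-1))$-regular. Hence
$\cK=\bigwedge^{v-1}\cK^*\otimes\det\cK$ is $\mu$-regular, where $\mu$ is
the asserted bound. We have $\mu\ge0$, because $\cK(\mu)\subset\cF(\mu)$
has nonzero sections. The exact sequence now shows that $X$ is
$(\mu-1)$-normal and that $H^i(\cO_X(\mu-1-i))=0$ for $1\le i\le n$. Thus
$\reg X\le\mu$.
\end{proof}

\begin{Theorem}\label{regularity}
Let $X$ be nondegenerate and not a complete intersection.
\par\noindent{\rm(i)} If $e=2$ and $n\ge4$, then $\reg X\le d-\binom n2$.
\par\noindent{\rm(ii)} For every $e$ there is a number $n_0(e)$ such that
$\reg X\le d-n^2/5$ if $n\ge n_0(e)$.
\end{Theorem}

\begin{proof}
(i) By Proposition \ref{ranktwo}, $W=\PP^r$ is $n$-covered, and
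$\delta_n=1$. Lemma \ref{bound} with $b=n$ and $V_j=\CC z_1^j$ gives
$\reg X\le d+n-\binom{n+1}2=d-\binom n2$.

(ii) Fix $e$ and let $n$ be large. Put $t=\lfloor n/(8e)\rfloor$, and let
$W$ be the $(t+1)$-covered envelope of Theorem \ref{structure}. Then
$D\le n/8$.

\smallskip
\emph{Case 1: $c=1$.}
Put $b=n-2-D$. We claim that $W$ is $b$-covered. Otherwise $W$ is
$k$-covered but not $(k+1)$-covered for some $k<b$, and then
$\delta_k\ge e+2$. Cut $X$ and $W$ by $e$ general hyperplanes. The section
of $W$ is smooth and not $(k+1)$-covered. It is $k$-covered, because the
lines of $T_k(q)$ form a subset of $\PP^{r-1}$ of dimension at least $e$.
The number $\delta_k$ drops by $e$. By Proposition \ref{ranktwo}, the
section of $X$ is a complete intersection. Then so is $X$, a contradiction.

For all $j\le n$ choose $V_j$ mapping isomorphically onto $\bar A_j$. We
have $\dim\bar A_j\le\deg W$, with equality for $j\ge D$. Since
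$\delta_b\ge1$, Lemma \ref{bound} gives
$$\reg X\le d+n+\deg W\left(\binom{D+3}2-\binom{n-1-2D}2\right).$$
As $D\le n/8$, this is at most $d-n^2/5$ for large $n$.

\smallskip
\emph{Case 2: $c\ge2$.}
Put $b=t+1$. Then $\delta_b\ge1$ by \eqref{delta}. Since $\bar A$ has
dimension at least $2$, we have $\dim\bar A_j\ge j+1$. Therefore
$$\sum_{j<b}(b-j)\dim\bar A_j\ge\binom{b+2}3\ge\frac{n^3}{6(8e)^3}.$$
It suffices to find spaces $V_j$ for $b\le j\le n$ whose dimensions are
bounded by a constant $C$ depending only on $e$. For then Lemma \ref{bound}
gives $\reg X\le d+n+Cn^2-n^3/(6(8e)^3)$.

Let $R=\gr\cO_Z$ for a fiber $Z$. By Proposition \ref{fibers}, there is a
constant $h$ depending only on $e$ such that $\dim R_{i_0}\le h$ for some
$i_0$ between $b/4$ and $b/2$. Since $n$ is large, $h<b/4$. By Macaulay's
theorem, $\dim R_i$ does not increase for $i\ge i_0$. Hence
$\dim R_i=\dim R_{i+1}\le h$ for some $i$ with $i_0\le i<b$. By Gotzmann's
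theorems [BH, Section 4.3], there is a subscheme $\Gamma\subset\PP^{e-2}$ of
length at most $h$ such that $R_j$ is a quotient of $(\CC[z]/I_\Gamma)_j$
for all $j\ge i$.

Fix $h(e-2)+1$ linear forms $u_s\in\CC[z]$ in general position. One of them
vanishes at no point of $\Gamma$, and $\CC[z]_h$ maps onto
$H^0(\cO_\Gamma(h))$. So the space $V_j=\sum_su_s^{j-h}\,\CC[z]_h$ maps onto
$R_j$ for $j\ge b$. It is independent of $Z$, and its dimension is bounded
in terms of $e$.
\end{proof}

\begin{Corollary}\label{EG}
The inequality $\reg X\le d-e+1$ holds for every smooth nondegenerate
variety of codimension two. For every $e$ it holds for all smooth
nondegenerate varieties of codimension $e$ and sufficiently large
dimension. In these cases the Rees algebra of $\mm$ also has regularity at
most $d-e+1$.
\end{Corollary}

\begin{proof}
A complete intersection of forms of degrees $d_i\ge2$ has regularity
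$\sum d_i-e+1\le d-e+1$. For $e=2$ and $n\le3$ see [GLP], [L1] and [K2]. The
remaining cases follow from Theorem \ref{regularity}. The regularity of the
Rees algebra is at most $\reg(A)+1=\reg X$ by [HPT, Theorem 5.7].
\end{proof}

\noindent{\it Remark.} The factor three in Theorem \ref{main}(ii) comes
from the use of Zak's theorem in Step 2 of Proposition \ref{equation}. By
Theorem \ref{surjective}, the full Peskine--Van de Ven conjecture would
follow if that proposition held for $n>(k+1)(e-1)$. We do not know whether
it does.

\section*{References}

\noindent[AO] A.~Alzati and G.~Ottaviani, A linear bound on the
$t$-normality of codimension two subvarieties of $\PP^n$, J. Reine Angew.
Math. 409 (1990), 35--40.\par
\noindent[Ba] W.~Barth, Transplanting cohomology classes in
complex-projective space, Amer. J. Math. 92 (1970), 951--967.\par
\noindent[BE] R.~Beheshti and D.~Eisenbud, Fibers of generic projections,
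Compos. Math. 146 (2010), 435--456.\par
\noindent[BEL] A.~Bertram, L.~Ein and R.~Lazarsfeld, Vanishing theorems, a
theorem of Severi, and the equations defining projective varieties, J.
Amer. Math. Soc. 4 (1991), 587--602.\par
\noindent[BH] W.~Bruns and J.~Herzog, Cohen--Macaulay rings, Cambridge,
1998.\par
\noindent[EG] D.~Eisenbud and S.~Goto, Linear free resolutions and minimal
multiplicity, J. Algebra 88 (1984), 89--133.\par
\noindent[GLP] L.~Gruson, R.~Lazarsfeld and C.~Peskine, On a theorem of
Castelnuovo, and the equations defining space curves, Invent. Math. 72
(1983), 491--506.\par
\noindent[GP] L.~Gruson and C.~Peskine, On the smooth locus of aligned
Hilbert schemes, the $k$-secant lemma and the general projection theorem,
Duke Math. J. 162 (2013), 553--578.\par
\noindent[H] R.~Hartshorne, Varieties of small codimension in projective
space, Bull. Amer. Math. Soc. 80 (1974), 1017--1032.\par
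\noindent[HPT] J.~Herzog, D.~Popescu and N.~V.~Trung, Gr\"obner bases and
regularity of Rees algebras, arXiv preprint, January 2001.\par
\noindent[K1] S.~Kwak, Castelnuovo regularity for smooth subvarieties of
dimensions 3 and 4, J. Algebraic Geom. 7 (1998), 195--206.\par
\noindent[K2] S.~Kwak, Castelnuovo--Mumford regularity bound for smooth
threefolds in $\PP^5$ and extremal examples, J. Reine Angew. Math. 509
(1999), 21--34.\par
\noindent[KP] S.~Kwak and J.~Park, A bound for Castelnuovo--Mumford
regularity by double point divisors, arXiv:1406.7404.\par
\noindent[L1] R.~Lazarsfeld, A sharp Castelnuovo bound for smooth surfaces,
Duke Math. J. 55 (1987), 423--429.\par
\noindent[L2] R.~Lazarsfeld, Positivity in algebraic geometry I, II,
Springer, 2004.\par
\noindent[Le] C.~Lech, Note on multiplicities of ideals, Ark. Mat. 4 (1960),
63--86.\par
\noindent[M] J.~Mather, Generic projections, Ann. of Math. 98 (1973),
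226--245.\par
\noindent[MP] J.~McCullough and I.~Peeva, Counterexamples to the
Eisenbud--Goto regularity conjecture, J. Amer. Math. Soc. 31 (2018),
473--496.\par
\noindent[PLS] T.~Peternell, J.~Le Potier and M.~Schneider, Vanishing
theorems, linear and quadratic normality, Invent. Math. 87 (1987),
573--586.\par
\noindent[R1] Z.~Ran, On projective varieties of codimension 2, Invent.
Math. 73 (1983), 333--336.\par
\noindent[R2] Z.~Ran, Syst\`emes lin\'eaires complets de sections
hypersurfaces sur les vari\'et\'es projectives de codimension 2, C. R. Acad.
Sci. Paris 298 (1984).\par
\noindent[Sc] M.~Schneider, Vector bundles and low-codimensional
submanifolds of projective space: a problem list, Banach Center Publ. 26,
Part 2 (1990), 209--222.\par
\noindent[UY] K.~Uhlenbeck and S.-T.~Yau, On the existence of
Hermitian--Yang--Mills connections in stable vector bundles, Comm. Pure
Appl. Math. 39 (1986), S257--S293.\par
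\noindent[Z] F.~L.~Zak, Tangents and secants of algebraic varieties, Transl.
Math. Monogr. 127, Amer. Math. Soc., 1993.

\end{document}
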